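\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OD}{\mathrm{OD}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\Ord}{\mathrm{Ord}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Pw}{\mathcal{P}_{\omega_1}}
\newcommand{\cat}{{}^\frown}

\title{Translating supercompactness measures on $\omega_1$\\ into extenders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a translation procedure that turns a supercompactness measure on $\omega_1$ into the extenders of a model of $ZFC$. It uses no fine structure, no iteration strategies and no smallness assumption. We apply it to the theory $ZF+AD+{}$``$\omega_1$ is supercompact''. We show that this theory proves the existence of a transitive model of $ZFC$ with a proper class of Woodin cardinals in which $\Ord$ is Woodin. Blue, Larson and Sargsyan have shown that the same theory is weaker than a Woodin limit of Woodin cardinals. Its consistency strength therefore lies strictly between the definable form and the full form of a Woodin limit of Woodin cardinals.
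\end{abstract}

Models of determinacy and hod mice carry their strength in measures and iteration strategies, while the large cardinal hierarchy measures strength by extenders. A translation procedure converts the first kind of information into the second. Steel introduced such procedures in \cite{DMATM}, and Zhu, in unpublished work, extended them to hod mice below $AD_{\mathbb R}+{}$``$\Theta$ is regular''. Sargsyan \cite{Sar} found a local procedure. With it he obtained a strong cardinal and a proper class of Woodin cardinals from stationarily many derived models of $\theta_0<\Theta$.

The determinacy theories now under study are far stronger than these. A central one is $ZF+AD+{}$``$\omega_1$ is supercompact''. Woodin proved it consistent from a proper class of Woodin limits of Woodin cardinals, and Ikegami and Trang \cite{IT} conjectured that it is equiconsistent with a single such cardinal. Blue, Larson and Sargsyan \cite{Nairian} showed that it is strictly weaker; it holds in their Nairian models, which are built from hod mice (see also \cite{GMS,Square}). This left open how far below a Woodin limit of Woodin cardinals the theory lies. The lower bounds known to us are in the region of $AD_{\mathbb R}+{}$``$\Theta$ is measurable'' \cite{Trang,TW}. The related problem of failures of square has led to a proper class of strong cardinals and Woodin cardinals \cite{JSSS} and to the Largest Suslin Axiom \cite{LSA}. Sargsyan and Trang \cite{Sealing} argue that the core model induction, in its present form, cannot go much further.

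We show that the theory falls short of a Woodin limit of Woodin cardinals by at most the difference between definable classes and arbitrary ones. Recall that $\kappa$ is \emph{$A$-strong}, for a class $A$, if for every $\beta$ there is an elementary $j:V\to N$ with critical point $\kappa$ such that $j(\kappa)>\beta$, $V_\beta\subseteq N$ and $j(A)\cap V_\beta=A\cap V_\beta$. The scheme \emph{$\Ord$ is Woodin} says that for every class $A$ definable from parameters there is an $A$-strong cardinal. Together with a proper class of Woodin cardinals, it says that $\Ord$ is a Woodin limit of Woodin cardinals with respect to definable classes.

\medskip
\noindent\textbf{Main Theorem.} \emph{Assume $ZF+AD+{}$``$\omega_1$ is supercompact''. Then there is a transitive model of $ZFC+{}$``there is a proper class of Woodin cardinals''${}+{}$``$\Ord$ is Woodin''.}
\medskip

As in \cite{DMATM} and \cite{Sar}, the extenders of our model are read off from an operator that is given in advance. The operator comes from a variant of Radin forcing \cite{Radin} in its supercompact form \cite{FW}. We make the measure sequence absorb every definable measure by combining the repeat point argument with Laver's device of guessing a least counterexample \cite{Laver}. Mixing Baire category with a supercompactness measure goes back to Kechris and Woodin \cite{KeW}; see also the weakly comeager sets of \cite{MS}. The main new step is Lemma~\ref{comparison}, which takes the place of the comparison theorem for mice. It shows that two of our constructions absorb one another, and that each round of absorption gives agreement for one more quantifier.

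We do not obtain an exact equiconsistency, and our model is not a mouse. Determinacy is used only for the Baire property and for one theorem of Woodin (Theorem~\ref{woodin}).

\section{The translation procedure}

We work in $ZF+DC$. A \emph{measure} is a countably complete ultrafilter, possibly principal. A \emph{supercompactness measure} on $\Pw(Y)$ is a fine measure that is normal, that is, closed under diagonal intersections. Normality has the following equivalent form: if almost every $\sigma$ has an element $a$ with $\psi(\sigma,a)$, then there is one $a$ such that $\psi(\sigma,a)$ holds for almost every $\sigma$. We say that $\omega_1$ is \emph{supercompact} if every $\Pw(Y)$ carries a supercompactness measure.

Set
\[
\lambda_m=\omega_1+\omega\cdot m,\qquad \lambda=\sup_{m<\omega}\lambda_m,\qquad X=V_{\lambda+1}.
\]
Throughout this section we assume the following.
\begin{enumerate}
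\item[$(\dagger)$] Every set of reals has the Baire property, $\Lambda>\lambda$ is a limit ordinal, and $\mu$ is a supercompactness measure on $\Pw(V_\Lambda)$.
\end{enumerate}

For a set $B$, let $\OD_B$ be the class of sets definable from ordinals and the two parameters $\mu$ and $B$. It has a canonical well-order, and the word ``least'' refers to this order. The corresponding class $\HOD_B$ is a model of $ZFC$. We write $\OD_{B,C}$ for $\OD_{(B,C)}$, and we let
\[
K_\gamma(B)=V_\gamma\cap\HOD_B .
\]
The goal of this section is the following theorem.

\begin{theorem}\label{translation}
Assume $(\dagger)$. Let $\varphi$ be a formula such that for every set $B$ there is $\theta\in[\omega_1,\Lambda)$ with $K_{\theta+1}(B)\models\varphi(\theta)$. Then there are a countable transitive $M\models ZFC$ and an ordinal $\alpha\in M$ such that
\begin{enumerate}
\item $V_\alpha^M\prec M$,
\item in $M$, $\alpha$ is $A$-strong for every class $A$ definable from parameters in $V^M_\alpha$,
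\item $V^M_{\theta+1}\models\varphi(\theta)$ for some $\theta\in M$ above $\alpha$.
\end{enumerate}
Consequently $M$ satisfies ``$\Ord$ is Woodin'' and ``there is a proper class of $\theta$ such that $V_{\theta+1}\models\varphi(\theta)$''.
\end{theorem}

We begin with two lemmas on the models $K_\gamma(B)$. Since $\mu$ projects to a nonprincipal measure on $\omega_1$, there is no $\omega_1$-sequence of distinct reals. It follows by induction that $K_\gamma(B)$ is countable for every $\gamma<\omega_1$.

\begin{lemma}\label{conservative}
Suppose $\mathcal U\in\OD_B$ is a measure on a set $I$, and $\gamma<\omega_1$. Then $K_\gamma(B,i)=K_\gamma(B)$ for $\mathcal U$-almost every $i$.
\end{lemma}

\begin{proof}
Let $Y=K_\gamma(B)$. Suppose that for almost every $i$ some subset of $Y$ is in $\OD_{B,i}\setminus\OD_B$, and let $Z_i$ be the least one. The set
\[
Z=\{y\in Y: y\in Z_i\text{ for almost every } i\}
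\]
is in $\OD_B$. As $Y$ is countable, $Z_i=Z$ for almost every $i$, a contradiction.

So for almost every $i$, all subsets of $Y$ in $\OD_{B,i}$ are in $\OD_B$. For such an $i$, the set $K_\gamma(B,i)\setminus Y$ has no $\in$-minimal element, and so it is empty.
\end{proof}

\begin{lemma}\label{collapse}
Suppose $\alpha<\omega_1\le\theta<\Lambda$ and $K_{\theta+1}(B)\models\varphi(\theta)$. Then for $\mu$-almost every $\tau$ there is a countable $\bar\theta>\alpha$ such that $K_{\bar\theta+1}(B,\tau)\models\varphi(\bar\theta)$.
\end{lemma}

\begin{proof}
Let $H=K_{\theta+1}(B)$. We first claim that for almost every $\tau$, every subset of $K_\theta(B)\cap\tau$ in $\OD_{B,\tau}$ has the form $Z\cap\tau$ with $Z\in H\cap\tau$. Otherwise let $Z_\tau$ be the least counterexample, and let
\[
Z=\{y\in K_\theta(B):y\in Z_\tau\text{ for almost every }\tau\}.
\]
Then $Z\in H$. By normality and fineness, $Z_\tau=Z\cap\tau$ and $Z\in\tau$ for almost every $\tau$, a contradiction.

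Almost every $\tau$ also includes $(\alpha+1)\cup\{\theta\}$ and is such that $H\cap\tau$ is an elementary substructure of $(H,\in,\mathrm{rank})$. Fix such a $\tau$ satisfying the claim. Let $\pi:H\cap\tau\to\bar H$ be the transitive collapse, and let $\bar\theta=\pi(\theta)>\alpha$. The map $\pi$ and all elements of its domain are in $\OD_{B,\tau}$, so $\bar H\subseteq K_{\bar\theta+1}(B,\tau)$.

Conversely, suppose $z\in K_{\bar\theta+1}(B,\tau)$ and $z\subseteq\bar H$. Then $\pi^{-1}[z]$ is a subset of $K_\theta(B)\cap\tau$ in $\OD_{B,\tau}$. So it equals $Z\cap\tau$ for some $Z\in H\cap\tau$, and $z=\pi(Z)\in\bar H$. By $\in$-induction, $\bar H=K_{\bar\theta+1}(B,\tau)$.
\end{proof}

\subsection{Pairs}

Let $\bP\subseteq V_\Lambda$ be a nonempty partial order. We never pass to a generic extension of $V$. Instead we use filters on the countable orders $\bP\cap\sigma$.

\begin{definition}
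A \emph{$\bP$-pair} is a pair $(\sigma,g)$ such that $\sigma\in\Pw(V_\Lambda)$, $g$ is a filter on $\bP\cap\sigma$, and for every $p\in\bP\cap\sigma$, $g$ contains either $p$ or a condition incompatible with $p$ in $\bP\cap\sigma$.
\end{definition}

For fixed $\sigma$, these filters form a $G_\delta$ subset of $2^{\bP\cap\sigma}$, hence a Polish space. The sets $N_p=\{g:p\in g\}$, for $p\in\bP\cap\sigma$, are nonempty and form a base. By $(\dagger)$, every subset of this space has the Baire property.

Given a set $W$ of $\bP$-pairs, let $W_\sigma=\{g:(\sigma,g)\in W\}$. We write $p\Vdash W$, and say that $p$ \emph{forces} $W$, if $W_\sigma$ is comeager in $N_p$ for $\mu$-almost every $\sigma$. We say that \emph{almost all pairs} are in $W$ if $W_\sigma$ is comeager for $\mu$-almost every $\sigma$. In that case every condition forces $W$.

Forcing is preserved by strengthening $p$, by enlarging $W$ and by countable intersections, and no condition forces $\emptyset$. By normality, if for each $a\in V_\Lambda$ almost all pairs are in $W^a$, then almost all pairs $(\sigma,g)$ are in $\bigcap_{a\in\sigma}W^a$.

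\begin{lemma}\label{forcing}
Let $W$ and $W^a$, for $a\in V_\Lambda$, be sets of $\bP$-pairs.
\begin{enumerate}
\item The conditions that force $W$ or force its complement are dense.
\item If the conditions forcing $W$ are dense below $p$, then $p\Vdash W$. If they are dense in $\bP$, then almost all pairs are in $W$.
\item For almost all pairs $(\sigma,g)$ and all $a\in\sigma$,
\[
(\sigma,g)\in W^a\iff\exists p\in g\ (p\Vdash W^a).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $p$. By the Baire property, every $\sigma$ containing $p$ contains some $q\le p$ such that $W_\sigma$ is comeager or meager in $N_q$. By normality, the same $q$ and the same alternative work for almost every $\sigma$.

(2) By normality and fineness, almost every $\sigma$ has two properties. First, $W_\sigma$ is comeager in $N_q$ for every $q\in\sigma$ that forces $W$. Second, such $q$ are dense below $p$ in $\bP\cap\sigma$. Hence $W_\sigma$ is comeager in $N_p$. The second assertion is proved in the same way.

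(3) Fix $a$. By (1) and the argument for (2), almost all pairs $(\sigma,g)$ have the following properties. Some $q\in g$ forces $W^a$ or its complement, and whenever $q\in g$ forces one of these two sets, $(\sigma,g)$ is in that set. This gives the equivalence for $a$. Now take the diagonal intersection.
\end{proof}

\subsection{The construction}

A \emph{history} is a sequence of elements of $X$ whose length is a countable ordinal. For histories, $h\subseteq h'$ means that $h$ is an initial segment of $h'$. We write $h\cat x$ for the result of appending $x\in X$ to $h$.

Fix an arbitrary set $S$. By recursion on ordinals $\xi$ we define, for all histories $h$ simultaneously, a family $U^h_\xi$ of sets of histories.

\begin{definition}\label{construction}
Suppose $U_\eta^h$ has been defined for all $\eta<\xi$ and all $h$.
\begin{enumerate}
\item A set $A$ of histories is \emph{$\xi$-large} if $A\in U^h_\eta$ for all $h\in A$ and all $\eta<\xi$.
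\item $\bP_\xi$ is the set of all $(h,A)$ such that $A$ is $\xi$-large and $h\in A$. We put $(h',A')\le(h,A)$ if $h\subseteq h'$ and $A'\subseteq A$. We call $h$ the \emph{stem} of $(h,A)$. An extension with the same stem is \emph{direct}.
\item For a $\bP_\xi$-pair $(\sigma,g)$, let $h_g$ be the union of the stems of the conditions in $g$. This is a history. The pair \emph{accepts} a measure $\nu$ on $X$ if
\[
\{x\in X:h_g\cat x\in A\}\in\nu\quad\text{for every }(h,A)\in g.
\]
\item $\nu_\xi(\sigma,g)$ is the least measure on $X$ in $\OD_{S,\sigma,g}$ that $(\sigma,g)$ does not accept. If there is none, it is the principal measure at $\emptyset$.
\item $\W^h_\xi$ is the family of all sets of $\bP_\xi$-pairs that are forced in $\bP_\xi$ by some condition with stem $h$.
\item $U_\xi^h$ is the family of all sets $A$ of histories such that $[A]_\xi\in\W_\xi^h$, where
\[
[A]_\xi=\bigl\{(\sigma,g):\{x\in X:h_g\cat x\in A\}\in\nu_\xi(\sigma,g)\bigr\}.
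\]
\end{enumerate}
\end{definition}

All the orders $\bP_\xi$ are contained in $V_{\lambda+7}$, so the previous subsection applies to them. The next lemma is their Prikry property.

\begin{lemma}\label{prikry}
For all $\rho$ and $h$, both $\W_\rho^h$ and $U_\rho^h$ are measures, and $U^h_\rho$ concentrates on extensions of $h$.
\end{lemma}

\begin{proof}
We use induction on $\rho$. By the induction hypothesis, for each $\eta\le\rho$ the set of all histories is $\eta$-large, and so is any countable intersection of $\eta$-large sets. Hence countably many conditions of $\bP_\eta$ with the same stem have a common direct extension. It follows that $\W_\rho^h$ is a proper countably complete filter, and that every condition of $\bP_\eta$ with stem $h$ has a direct extension forcing any given member of $\W^h_\eta$.

Fix a set $W$ of $\bP_\rho$-pairs, and let $G=\{h:W\in\W^h_\rho\}$. If $(h,C)\Vdash W$, then $(h',C)\Vdash W$ for every $h'\in C$ extending $h$. Therefore $G$ is $\rho$-large.

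\medskip
\noindent\emph{Claim.} If $\xi<\rho$ and $G\in U_\xi^h$, then $h\in G$.

\smallskip
\noindent\emph{Proof.} Fix $(h,C)\in\bP_\xi$ forcing $[G]_\xi$, and let
\[
A=G\cup\{h'\in C:h\subseteq h'\}.
\]
We have
\begin{equation}\label{star}
G\in U_\xi^{h'}\quad\text{for every }h'\in A.
\end{equation}
For $h'\in G$ this holds because $G$ is $\rho$-large. For the other $h'$ it holds because $(h',C)\le(h,C)$.

Next we observe the following.
\begin{enumerate}
\item[$(*)$] If $\xi<\eta\le\rho$, $A$ is $\eta$-large and $h'\in A$, then the conditions with stem in $G$ are dense below $(h',A)$ in $\bP_\eta$.
\end{enumerate}
Indeed, let $(h_1,A_1)\le(h',A)$. Then $A_1\cap G\in U_\xi^{h_1}$, by (\ref{star}) and the $\eta$-largeness of $A_1$. So some $h_2\in A_1\cap G$ extends $h_1$, and $(h_2,A_1)\le(h_1,A_1)$.

We now show by induction on $\eta\le\rho$ that $A$ is $\eta$-large. Only the successor step needs proof. Suppose that $\eta<\rho$, $A$ is $\eta$-large and $h'\in A$. We must show that $A\in U^{h'}_\eta$. This is clear if $h'\in G$, so assume that $h'\in C$ and $h\subseteq h'$.
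\begin{itemize}
\item If $\eta<\xi$, then $U_\eta^{h'}$ concentrates on extensions of $h'$ that lie in $C$, and these are in $A$.
\item If $\eta=\xi$, use (\ref{star}).
\item Suppose $\eta>\xi$. Since $G$ is $\rho$-large, every condition of $\bP_\eta$ with stem in $G$ has a direct extension forcing $[G]_\eta$. By $(*)$ and Lemma~\ref{forcing}(2), $(h',A)$ forces $[G]_\eta$. Thus $G\in U_\eta^{h'}$, and so $A\in U_\eta^{h'}$.
\end{itemize}

So $(h,A)\in\bP_\rho$. Every condition of $\bP_\rho$ with stem in $G$ has a direct extension forcing $W$. By $(*)$ with $\eta=\rho$, we get $(h,A)\Vdash W$. This proves the claim.
\medskip

Let $G^c$ be the set of histories not in $G$. The $U_\xi^h$ for $\xi<\rho$ are ultrafilters, so the claim shows that $G^c$ is $\rho$-large. If $h\in G^c$, then every extension of $(h,G^c)$ has its stem outside $G$, and hence does not force $W$. By Lemma~\ref{forcing}(1) and (2), $(h,G^c)$ forces the complement of $W$. Thus $\W^h_\rho$ is an ultrafilter.

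The map $A\mapsto[A]_\rho$ preserves complements and countable intersections, so $U_\rho^h$ is a measure. Any condition with stem $h$ forces $h\subseteq h_g$, so $U_\rho^h$ concentrates on extensions of $h$.
\end{proof}

The collection of $\xi$-large sets shrinks as $\xi$ grows. It cannot shrink at every step, since there is no injection of $\Ord$ into a set. Let $\rho$ be least such that every $\rho$-large set is $(\rho+1)$-large, and set
\[
\bP^S=\bP_\rho,\qquad \W^{S,h}=\W^h_\rho .
\]
We refer to $\bP^S$-pairs as \emph{$S$-pairs}. The measure $\W^{S,h}$ is definable from $\mu$, $S$ and $h$, uniformly in $S$ and $h$.

\begin{lemma}\label{accept}
Almost all $S$-pairs $(\sigma,g)$ accept every measure on $X$ in $\OD_{S,\sigma,g}$.
\end{lemma}

\begin{proof}
Let $(h,A)\in\bP_\rho$. Then $A$ is $(\rho+1)$-large, so $[A]_\rho\in\W_\rho^{h'}$ for all $h'\in A$. Hence every extension of $(h,A)$ has a direct extension forcing $[A]_\rho$, and so $(h,A)\Vdash[A]_\rho$.

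By Lemma~\ref{forcing}(3), almost all pairs $(\sigma,g)$ belong to $[A]_\rho$ for every $(h,A)\in g$. This says that $(\sigma,g)$ accepts $\nu_\rho(\sigma,g)$. By the definition of $\nu_\rho(\sigma,g)$, the pair then accepts every measure on $X$ in $\OD_{S,\sigma,g}$.
\end{proof}

\subsection{Typical pairs and their models}

For an $S$-pair $(\sigma,g)$, let $\delta_\sigma=\sup(\sigma\cap\omega_1)$ and
\[
M^S(\sigma,g)=K_{\delta_\sigma}(S,\sigma,g).
\]
This is a countable transitive set.

\begin{lemma}\label{bounded}
\begin{enumerate}
\item Let $h$ be a history and $\gamma<\omega_1$. For $\W^{S,h}$-almost every $(\sigma,g)$, we have $\gamma<\delta_\sigma$ and $K_\gamma(S,\sigma,g)=K_\gamma(S,h)$.
\item For almost all $S$-pairs, $\delta_\sigma$ is a limit ordinal and $M^S(\sigma,g)\subseteq\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\W^{S,h}$-almost every pair, $h$ is an initial segment of $h_g$ and is therefore in $\OD_g$. So (1) follows from fineness and Lemma~\ref{conservative}.

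For (2), fix $\gamma<\omega_1$. For each $h$, the countable set $K_\gamma(S,h)$ is included in almost every $\sigma$. So by (1), every condition has a direct extension forcing $K_\gamma(S,\sigma,g)\subseteq\sigma$. By Lemma~\ref{forcing}(2), this inclusion holds for almost all pairs. Now take the diagonal intersection over $\gamma$, and note that $\sigma\cap\omega_1$ is a limit ordinal for almost every $\sigma$.
\end{proof}

A \emph{name} is a subset $\dot Y$ of $\bP^S\times V_{\omega_1}$. Names are elements of $V_\Lambda$. We let
\[
\dot Y[\sigma,g]=\{a\in M^S(\sigma,g):\exists p\in g\ (p,a)\in\dot Y\}.
\]
Given a formula $\psi$, names $\dot Y_1,\dots,\dot Y_n$ and a finite sequence $\vec a$ from $V_{\omega_1}$, let $W(\psi,\dot Y_1,\dots,\dot Y_n,\vec a)$ be the set of $S$-pairs $(\sigma,g)$ such that the entries of $\vec a$ are in $M^S(\sigma,g)$ and
\[
\bigl(M^S(\sigma,g),\in,\dot Y_1[\sigma,g],\dots,\dot Y_n[\sigma,g]\bigr)\models\psi(\vec a).
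\]

\begin{definition}\label{typical}
An $S$-pair $(\sigma,g)$ is \emph{$S$-typical} if
\begin{enumerate}
\item $\delta_\sigma$ is a limit ordinal and $M^S(\sigma,g)\subseteq\sigma$,
\item $(\sigma,g)$ accepts every measure on $X$ in $\OD_{S,\sigma,g}$,
\item every subset of $M^S(\sigma,g)$ in $\OD_{S,\sigma,g}$ equals $\dot Y[\sigma,g]$ for some name $\dot Y\in\sigma$,
\item whenever $W=W(\psi,\dot Y_1,\dots,\dot Y_n,\vec a)$, with the names and the entries of $\vec a$ in $\sigma$, we have $(\sigma,g)\in W$ if and only if some $p\in g$ forces $W$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{manytypical}
Almost all $S$-pairs are $S$-typical.
\end{lemma}

\begin{proof}
Clauses 1 and 2 are Lemmas~\ref{bounded}(2) and~\ref{accept}. Clause 4 follows from Lemma~\ref{forcing}(3), because almost every $\sigma$ contains all formulas and is closed under forming finite sequences.

For clause 3, let $Z(\sigma,g)$ be the least counterexample, or $\emptyset$ if there is none. Let $W^a=\{(\sigma,g):a\in Z(\sigma,g)\}$, and let
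\[
\dot Y=\{(p,a)\in\bP^S\times V_{\omega_1}:p\Vdash W^a\}.
\]
By clause 1 and Lemma~\ref{forcing}(3), almost all pairs satisfy $\dot Y\in\sigma$ and $Z(\sigma,g)=\dot Y[\sigma,g]$. For these pairs there is no counterexample.
\end{proof}

Say that $x\in X$ \emph{continues} $g$ if $h_g\cat x\in A$ for every $(h,A)\in g$. Since $g$ is countable, a measure accepted by $(\sigma,g)$ concentrates on elements that continue $g$. The next lemma is the source of all our embeddings.

\begin{lemma}\label{lifting}
Suppose $(\sigma,g)$ is $S$-typical and $x$ continues $g$. Let $h^*=h_g\cat x$. Then for $\W^{S,h^*}$-almost every $(\sigma',g')$ and all names $\dot Y_1,\dots,\dot Y_n\in\sigma$,
\[
\bigl(M^S(\sigma,g),\in,\dot Y_i[\sigma,g]\bigr)_{i\le n}\prec\bigl(M^S(\sigma',g'),\in,\dot Y_i[\sigma',g']\bigr)_{i\le n}.
\]
\end{lemma}

\begin{proof}
Let $A^*=\bigcap\{A:(h,A)\in g\}$. Then $(h^*,A^*)$ is a condition of $\bP^S$ that extends every element of $g$. So $\W^{S,h^*}$-almost every $(\sigma',g')$ is $S$-typical and satisfies $\sigma\subseteq\sigma'$ and $g\subseteq g'$.

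Fix such a pair. Suppose the structure on the left satisfies $\psi(\vec a)$. The entries of $\vec a$ are in $\sigma$, so by clause 4 of Definition~\ref{typical}, some $p\in g$ forces $W(\psi,\dot Y_1,\dots,\dot Y_n,\vec a)$. As $p\in g'$, the same clause shows that $\vec a$ lies in the structure on the right and satisfies $\psi$ there.
\end{proof}

\subsection{Comparing two constructions}

We want to compare the models built from different parameters $S$. A parameter may have very high rank, so it cannot itself be an entry of a history. However, its effect on definability below a given rank can be recorded by a set of about that rank.

\begin{definition}
Let $\eta$ be a limit ordinal. We write $B\le_\eta B'$ if
\[
\OD_{B,z}\cap V_\eta\subseteq\OD_{B',z}\quad\text{for every }z\in V_\eta.
\]
We write $B\equiv_m B'$ if $B\le_{\lambda_m}B'$ and $B'\le_{\lambda_m}B$. We let $P_\eta(B)$ be the set of all triples $(z,y,y')$ such that $z\in V_\eta$, both $y$ and $y'$ are in $\OD_{B,z}\cap V_\eta$, and $y\le y'$ in the canonical well-order of $\OD_{B,z}$.
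\end{definition}

Clearly $P_\eta(B)\in V_{\eta+1}\cap\OD_B$. Also
\begin{equation}\label{approx}
B\le_\eta P_\eta(B),
\end{equation}
because $P_\eta(B)$ and $z$ define a well-order of $\OD_{B,z}\cap V_\eta$. The relation $\le_\eta$ implies $\le_{\eta'}$ for all limit $\eta'<\eta$. If $B\equiv_0B'$, then $K_\gamma(B)=K_\gamma(B')$ for all $\gamma<\omega_1$.

\begin{lemma}[Comparison]\label{comparison}
Let $m<\omega$. Suppose $(\sigma,g)$ is $S$-typical, $S'$ is a set, $h'$ is a history, and
\[
(S',h')\equiv_m(S,\sigma,g).
\]
Then for $\W^{S',h'}$-almost every $(\sigma',g')$, the model $M^S(\sigma,g)$ is a proper rank initial segment of $M^{S'}(\sigma',g')$, and
\[
M^S(\sigma,g)\prec_{\Sigma_m}M^{S'}(\sigma',g').
\]
\end{lemma}

\begin{proof}
We use induction on $m$, for all $S,\sigma,g,S',h'$ at once. Write $M=M^S(\sigma,g)$.

If $m=0$, then $M=K_{\delta_\sigma}(S',h')$, and the conclusion is Lemma~\ref{bounded}(1) with $\gamma=\delta_\sigma$.

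Suppose the lemma holds for $m$, and that $(S',h')\equiv_{m+1}(S,\sigma,g)$. Let $\nu$ be the image of $\W^{S',h'}$ under the map
\[
(\sigma',g')\mapsto P_{\lambda_m}(S',\sigma',g').
\]
Then $\nu$ is a measure on $V_{\lambda_m+1}$. It belongs to $V_{\lambda_{m+1}}$ and to $\OD_{S',h'}$, and therefore to $\OD_{S,\sigma,g}$. Since $(\sigma,g)$ is typical, it accepts the measure on $X$ generated by $\nu$. Hence $\W^{S',h'}$-almost every $(\sigma',g')$ has the following properties.
\begin{enumerate}
\item[(a)] $x=P_{\lambda_m}(S',\sigma',g')$ continues $g$.
\item[(b)] $(\sigma',g')$ is $S'$-typical, and $h'\subseteq h_{g'}$.
\item[(c)] $M$ is a proper rank initial segment of $M'=M^{S'}(\sigma',g')$.
\end{enumerate}
Here (c) is the case $m=0$. Fix such a pair, and let $h^*=h_g\cat x$. We show that $M\prec_{\Sigma_{m+1}}M'$.

\medskip
\noindent\emph{Claim.} $(S,h^*)\equiv_m(S',\sigma',g')$.

\smallskip
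\noindent\emph{Proof.} Since $x$ is the last entry of $h^*$, (\ref{approx}) gives $(S',\sigma',g')\le_{\lambda_m}(S,h^*)$. For the other direction, let $z\in V_{\lambda_m}$ and $y\in\OD_{S,h^*,z}\cap V_{\lambda_m}$. Then $y\in\OD_{S,\sigma,g,(x,z)}$. Both $y$ and $(x,z)$ are in $V_{\lambda_{m+1}}$, so our hypothesis gives $y\in\OD_{S',h',(x,z)}$. Both $h'$ and $x$ are in $\OD_{S',\sigma',g'}$. Hence $y\in\OD_{S',\sigma',g',z}$, which proves the claim.
\medskip

We now apply the induction hypothesis with the two sides exchanged, that is, to the $S'$-typical pair $(\sigma',g')$ and to $(S,h^*)$. It shows that for $\W^{S,h^*}$-almost every $(\sigma'',g'')$, the model $M''=M^S(\sigma'',g'')$ satisfies $M'\prec_{\Sigma_m}M''$. By (a) and Lemma~\ref{lifting}, $\W^{S,h^*}$-almost every such model also satisfies $M\prec M''$. So for a suitable $M''$,
\[
M\subseteq M'\prec_{\Sigma_m}M''\qquad\text{and}\qquad M\prec M''.
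\]

Let $\psi$ be $\Pi_m$ and let $a\in M$. If $M'\models\exists y\,\psi(y,a)$, then the same holds in $M''$, and hence in $M$. If $b\in M$ and $M\models\psi(b,a)$, then $\psi(b,a)$ holds in $M''$, and hence in $M'$. Thus $M\prec_{\Sigma_{m+1}}M'$.
\end{proof}

\subsection{The extenders}

We now prove Theorem~\ref{translation}. We use three pairs. The first determines $\alpha$. The second determines $M$, and it is built with the first as a parameter, so that $M$ can compute the embedding given by Lemma~\ref{lifting}. The third determines the target of this embedding.

Fix an $\emptyset$-typical pair $B=(\sigma_0,g_0)$. Let $\alpha=\delta_{\sigma_0}$ and
\[
M_0=M^\emptyset(\sigma_0,g_0)=K_\alpha(B).
\]
Define a measure $\mathcal U$ on triples by putting $W\in\mathcal U$ if and only if, for $\mu$-almost every $\tau$,
\[
\{(\sigma,g):(\tau,\sigma,g)\in W\}\in\W^{(B,\tau),\emptyset}.
\]
Then $\mathcal U\in\OD_B$. For a triple $(\tau,\sigma_1,g_1)$, write
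\[
S=(B,\tau),\qquad C=(S,\sigma_1,g_1),\qquad \delta=\delta_{\sigma_1},\qquad M=M^S(\sigma_1,g_1)=K_\delta(C).
\]
We claim that $\mathcal U$-almost every triple has the following properties.
\begin{enumerate}
\item[(i)] $(\sigma_1,g_1)$ is $S$-typical, and $\alpha<\delta$.
\item[(ii)] $K_{\alpha+1}(C)=K_{\alpha+1}(B)$.
\item[(iii)] There is $\bar\theta\in(\alpha,\delta)$ such that $V^M_{\bar\theta+1}\models\varphi(\bar\theta)$.
\item[(iv)] $P_\lambda(C)$ continues $g_0$.
\end{enumerate}
Property (i) follows from Lemma~\ref{manytypical} and fineness, and (ii) from Lemma~\ref{conservative}. For (iii), apply the hypothesis of the theorem to $B$, then Lemma~\ref{collapse}, and then Lemma~\ref{bounded}(1) with $\gamma=\bar\theta+1$. For (iv), the image of $\mathcal U$ under the map sending a triple to $P_\lambda(C)$ is a measure on $X$ in $\OD_B$, and so $(\sigma_0,g_0)$ accepts it.

Fix a triple satisfying (i)--(iv), and let $h^*=h_{g_0}\cat P_\lambda(C)$. Then $h^*\in\OD_C$. Together with (\ref{approx}), this gives
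\[
(\emptyset,h^*)\equiv_m C\quad\text{for every }m<\omega.
\]
By Lemmas~\ref{comparison} and~\ref{lifting} and the countable completeness of $\W^{\emptyset,h^*}$, we can fix an $\emptyset$-pair $(\sigma_2,g_2)$ such that $N=M^\emptyset(\sigma_2,g_2)$ has the following properties.
\begin{enumerate}
\item[(v)] $M$ is a proper rank initial segment of $N$, and $M\prec N$.
\item[(vi)] For all names $\dot Y_1,\dots,\dot Y_n\in\sigma_0$,
\[
(M_0,\in,\dot Y_i[\sigma_0,g_0])_{i\le n}\prec(N,\in,\dot Y_i[\sigma_2,g_2])_{i\le n}.
\]
\item[(vii)] For every name $\dot Y\in\sigma_0$ and every $a\in M$, we have $a\in\dot Y[\sigma_2,g_2]$ if and only if $a\in\dot Y[\sigma,g]$ for $\W^{\emptyset,h^*}$-almost every $(\sigma,g)$.
\end{enumerate}
In (vi) and (vii) the names are for $\bP^\emptyset$. Note that (vii) consists of only countably many requirements.

Since $N$ is a rank initial segment of a model of $ZFC$, (v) implies that $M\models ZFC$. By (ii), $M_0=V_\alpha^M$. By (v) and (vi), $M_0\prec M$. This gives clause 1 of the theorem, and (iii) is clause 3.

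Let $Y\in V^M_{\alpha+1}$. By (ii) and clause 3 of Definition~\ref{typical}, $Y=\dot Y[\sigma_0,g_0]$ for some name $\dot Y\in\sigma_0$. Set
\[
k(Y)=\dot Y[\sigma_2,g_2].
\]
By (vi), $k(Y)$ does not depend on the choice of the name, and
\begin{equation}\label{elem}
(M_0,\in,Y_1,\dots,Y_n)\prec(N,\in,k(Y_1),\dots,k(Y_n))
\end{equation}
for all $Y_1,\dots,Y_n\in V_{\alpha+1}^M$.

\begin{lemma}\label{extender}
Let $\beta\in(\alpha,\delta)$ be a limit ordinal. Then in $M$ there is an extender ultrapower embedding $j:M\to Q$, with $Q$ transitive and critical point $\alpha$, such that $j(\alpha)\ge\beta$, $V_\beta^M\subseteq Q$, and
\[
j(Y)\cap V^M_\beta=k(Y)\cap V^M_\beta\quad\text{for all }Y\in V^M_{\alpha+1}.
\]
\end{lemma}

\begin{proof}
Let $E$ be the function $Y\mapsto k(Y)\cap V_\beta^M$ on $V^M_{\alpha+1}$. By (vii), $E$ is ordinal definable from $\mu$, $B$, $h^*$ and $C$. Thus $E\in\OD_C$. Its arguments are in $\HOD_C$, so its values are in $\OD_C$; and these values are subsets of $\HOD_C$. Hence $E\in\HOD_C$. Its rank is less than $\delta$, so $E\in M$.

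Working in $M$, form the ultrapower by $E$. Its elements are classes $[a,f]$, where $a\in V_\beta^M$ and $f\in M$ is a function with domain $M_0$. We put $[a,f]\in[b,f']$ if
\[
(a,b)\in k(\{(u,v):f(u)\in f'(v)\}),
\]
and similarly for equality. As $V_\beta^M$ is closed under pairing, this definition uses only $E$. \L o\'s's theorem follows from (\ref{elem}) and choice in $M$, as usual.

Suppose $M$ contained a sequence $\langle(a_n,f_n):n<\omega\rangle$ with $[a_{n+1},f_{n+1}]\in[a_n,f_n]$ for all $n$. Let
\[
Y=\{(n,u,v)\in\omega\times M_0\times M_0:f_{n+1}(v)\in f_n(u)\}.
\]
By (\ref{elem}), $(n,a_n,a_{n+1})\in k(Y)$ for all $n$. The sequence $\langle a_n:n<\omega\rangle$ is in $N$. So by (\ref{elem}) again, $M_0$ contains a sequence $\langle u_n:n<\omega\rangle$ with $(n,u_n,u_{n+1})\in Y$ for all $n$. Then the sets $f_n(u_n)$ form an infinite descending $\in$-chain, which is impossible. So the ultrapower is well-founded. Let $Q$ be its transitive collapse and $j$ the canonical embedding.

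If $[b,f]\in[a,\mathrm{id}]$, we may assume that $f$ maps into $M_0$. By (\ref{elem}), $c=k(f)(b)$ is an element of $a$, and $[b,f]=[c,\mathrm{id}]$. Conversely, $c\in a$ implies $[c,\mathrm{id}]\in[a,\mathrm{id}]$. By $\in$-induction, $[a,\mathrm{id}]=a$ for all $a\in V_\beta^M$.

It follows that $V_\beta^M\subseteq j(M_0)$, so $j(\alpha)\ge\beta$. It also follows that for $a\in V_\beta^M$, $a\in j(Y)$ if and only if $a\in k(Y)$. Finally, if $u\in M_0$, then $j(u)=[u,\mathrm{id}]=u$ by (\ref{elem}). So the critical point of $j$ is $\alpha$.
\end{proof}

To prove clause 2 of the theorem, let $A$ be defined over $M$ by a formula $\psi$ with a parameter $p\in M_0$. Since $M_0\prec M$, the same formula defines $A\cap M_0$ over $M_0$. By (\ref{elem}), it defines $k(A\cap M_0)$ over $N$. Since $M\prec N$, we get
\[
k(A\cap M_0)\cap M=A.
\]
So for $\beta$ and $j$ as in Lemma~\ref{extender},
\[
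j(A)\cap V_\beta^M=j(A\cap M_0)\cap V_\beta^M=k(A\cap M_0)\cap V_\beta^M=A\cap V_\beta^M.
\]
As $\beta$ can be arbitrarily large in $M$, the cardinal $\alpha$ is $A$-strong in $M$.

It remains to check the last sentence of the theorem. Fix $\psi$. For every $p\in M_0$, the model $M$ satisfies ``there is a cardinal that is $\{y:\psi(y,p)\}$-strong'', and hence so does $M_0$. Thus $M_0$ satisfies this statement for all of its elements $p$. By elementarity, so does $M$. Therefore $\Ord$ is Woodin in $M$.

Similarly, by clause 3 and elementarity, for every $\xi<\alpha$ the model $M_0$ has some $\theta>\xi$ with $V_{\theta+1}\models\varphi(\theta)$. So $M_0$ has a proper class of such $\theta$, and hence so does $M$. This completes the proof of Theorem~\ref{translation}. \qed

\section{A conjecture of Ikegami and Trang}

The following conjecture appears in the introduction of \cite{IT}.

\begin{conjecture}[Ikegami--Trang]
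The following theories are equiconsistent.
\begin{enumerate}
\item $ZF+{}$``$\omega_1$ is supercompact''.
\item $ZF+AD+{}$``$\omega_1$ is supercompact''.
\item $ZFC+{}$``there is a Woodin limit of Woodin cardinals''.
\end{enumerate}
\end{conjecture}

As stated, the conjecture fails, by the following theorem.

\begin{theorem}[Blue--Larson--Sargsyan {\cite[Theorem 1.13]{Nairian}}]\label{bls}
The theory $ZF+AD_{\mathbb R}+{}$``$\omega_1$ is supercompact'' is strictly weaker in consistency strength than a Woodin limit of Woodin cardinals.
\end{theorem}

We show that the conjectured lower bound for the second theory does hold once Woodinness is required only for definable classes. Our Woodin cardinals come from the next result.

\begin{theorem}[Woodin, see {\cite[Section 5]{KW}}]\label{woodin}
Assume $ZF+DC+AD$, and let $Y$ be a set. Let $\Theta_Y$ be the supremum of the ordinals onto which $\mathbb R$ can be mapped by a function ordinal definable from $Y$. Then $\Theta_Y$ is a Woodin cardinal in the model of sets hereditarily ordinal definable from $Y$.
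\end{theorem}

Only one supercompactness measure is needed for our result.

\begin{theorem}\label{main}
Assume $ZF+DC+AD$, and suppose there is a supercompactness measure on $\Pw(V_{\Theta+\omega})$. Then there is a countable transitive model of $ZFC$ with a proper class of Woodin cardinals in which $\Ord$ is Woodin.
\end{theorem}

\begin{proof}
Let $\Lambda=\Theta+\omega$ and let $\mu$ be the given measure. We have $\lambda<\Theta$, and $AD$ implies that every set of reals has the Baire property. So $(\dagger)$ holds.

Let $\varphi$ be a formula such that, provably in $ZFC$, an ordinal $\theta$ is a Woodin cardinal if and only if $V_{\theta+1}\models\varphi(\theta)$. Given a set $B$, let $\theta=\Theta_{(\mu,B)}$. Then $\omega_1\le\theta\le\Theta<\Lambda$, and $K_{\theta+1}(B)\models\varphi(\theta)$ by Theorem~\ref{woodin}. Now apply Theorem~\ref{translation}.
\end{proof}

Supercompactness of $\omega_1$ implies $DC$ \cite[Theorem 1]{IT}, so the Main Theorem follows. Note that $\Ord$ is Woodin is equivalent to the Weak Vop\v enka Principle for definable classes \cite{Wilson}. It also gives a proper class of strong cardinals, and strong cardinals that reflect the class of strong cardinals.

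We finish by placing the second theory of the conjecture in the large cardinal hierarchy.

\begin{corollary}
The following theories are listed in strictly increasing order of consistency strength.
\begin{enumerate}
\item $(T_1)$ $ZFC+{}$``there is a proper class of Woodin cardinals''${}+{}$``$\Ord$ is Woodin''.
\item $(T_2)$ $ZF+AD+{}$``$\omega_1$ is supercompact''.
\item $(T_3)$ $ZFC+{}$``there is a Woodin limit of Woodin cardinals''.
\end{enumerate}
The same holds with $AD_{\mathbb R}$ in place of $AD$.
\end{corollary}

\begin{proof}
By the Main Theorem, $T_2$ proves that $T_1$ has a transitive model. Theorem~\ref{bls} gives the comparison with $T_3$. Both arguments apply to either form of $T_2$, since $AD_{\mathbb R}$ implies $AD$.
\end{proof}

\end{document}
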